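# Thermodynamics of a two-dimensional Bose gas: proof of universality and exact leading correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pressure of a dilute two-dimensional Bose gas with a bounded, repulsive, finite-range interaction is fixed by the mass $m$ and the scattering length $a$ up to terms of order $E^3$, where $E=\max(T,|\mu|)$. The result holds in the thermodynamic limit and uniformly in $\mu/T$, hence also across the Berezinskii–Kosterlitz–Thouless transition. It establishes universality to all orders in the running interaction constant $\tilde g$. We also compute the term of order $E^3$. It equals $-m^2\mathcal A\mu^3\Theta(\mu)/8\pi^2$, where $\mathcal A$ is the effective area of the potential, so that the error bound is optimal. The coefficient receives contributions from three-body correlations on all scales between the range of the potential and the healing length.

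## I. Introduction

Two dilute Bose gases with the same mass and scattering length are expected to share their low-temperature equation of state, whatever the shape of their interaction potentials. In two dimensions, Rançon and Dupuis [1] expressed this property as

$$P(\mu,T)=\frac{mT^2}{2\pi}\mathcal F\Big(\frac\mu T,\tilde g(T)\Big),\qquad \tilde g(T)=-\frac{4\pi}{\ln\big(\frac12\sqrt{2ma^2T}\big)+\gamma_E},\tag{1}$$

with $\mathcal F$ a universal function ($\hbar=k_B=1$, and $\gamma_E$ is Euler's constant). They obtained Eq. (1) by neglecting the strongly irrelevant couplings at the quantum critical point $\mu=T=0$, and computed $\mathcal F$ from a truncated renormalization-group flow. That calculation has recently been refined [2] and agrees at weak coupling with classical-field simulations [3]. These works do not bound the error in Eq. (1).

The rigorous results establish universality by computing the first terms of an expansion in $\tilde g$. The ground-state energy is known to leading order [4] and to Bogoliubov order [5], and the next coefficient has been obtained perturbatively [6]. At $T>0$, the leading interaction term of the free energy is known [7], as is a second-order upper bound below the Berezinskii–Kosterlitz–Thouless (BKT) temperature [8]. All these results have relative errors that vanish only as a power of $1/|\ln E|$.

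The shape of the potential should matter only at relative order $E\propto e^{-8\pi/\tilde g(E)}$, which no finite order of this expansion can reach. Effective-range corrections have been studied in Bogoliubov theory and in perturbative effective field theory [9–11], and a three-body parameter has been introduced [12]. The one-loop correction of Ref. [10] behaves as $\mu^3\ln\mu$.

Here we prove that there is a single function $\mathcal F$ such that, for every potential in the class defined in Sec. II,

$$P(\mu,T)=\frac{mT^2}{2\pi}\mathcal F\Big(\frac\mu T,\tilde g(T)\Big)-\frac{m^2\mathcal A}{8\pi^2}\,\mu_+^3+o(E^3)\tag{2}$$

as $E\to0$, uniformly in $\mu/T$. Here $\mu_+=\max(\mu,0)$, and $\mathcal A$ is the two-body quantity defined in Eq. (6). For each fixed $\mu/T\ne0$, of either sign, we also show that changing the potential at fixed $a$ changes the pressure by

$$\delta P=-\Big(\frac{\tilde g(T)}{4\pi}\Big)^2[\delta\mathcal A+o(1)]\,DP,\tag{3}$$

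where $D$ is the density. This has the form of a van der Waals excluded-area correction. The proof never evaluates $\mathcal F$. We differentiate the pressure along a family of potentials with constant $a$, and the derivative involves only local correlations. No knowledge of long-distance order is needed.

Section II introduces the model, and Sec. III states the results. Section IV gives the properties of the correlation functions that are used in Sec. V to compute the correction to scaling. In Sec. VI we compare with perturbation theory. Two technical estimates are proved in the Appendices.

## II. Model Hamiltonian

### A. Scattering length and effective area

From now on $2m=1$. On a square torus of side $L$ we consider

$$H=\int\psi^\dagger(-\Delta-\mu)\psi+\frac12\iint v(x-y)\,\psi^\dagger(x)\psi^\dagger(y)\psi(y)\psi(x).\tag{4}$$

We call $v$ *admissible* if it is radial, bounded, nonnegative, of finite range, and bounded away from zero near the origin. It need not be weak. The thermodynamic limit then exists and does not depend on the ensemble or the boundary conditions [13]. We choose the unit of length so that the potentials being compared vanish for $|r|>1$.

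The relative motion of two bosons is governed by $h=-2\Delta+v$. Let $f$ be the radial solution of $hf=0$ that equals $\ln(|r|/a)$ for $|r|\geq1$. Then

$$c\le f\le C\ln(2+|r|),\qquad|\nabla f|\le\frac{C}{1+|r|},\qquad\int vf=4\pi,\tag{5}$$

where $c$ and $C$ denote positive constants. The effective area is

$$\mathcal A=\int d^2r\,\big[\ln^2(|r|/a)-f(r)^2\big].\tag{6}$$

It is the effective-range parameter in $\frac\pi2\cot\delta_0(k)=\ln(kae^{\gamma_E}/2)+\mathcal Ak^2/2\pi+\cdots$.

For a soft disc $v=2k^2\Theta(1-|r|)$ one finds $\ln a=-I_0(k)/kI_1(k)$ and $\mathcal A=\pi(\frac12+k^{-2}+\ln a)$. The ratio $\mathcal A/a^2$ thus takes all values in $(-\infty,\pi/2)$, and $\mathcal A$ is not determined by $a$.

### B. Interpolation at fixed scattering length

Let $v_0$ and $v_1$ be admissible, with the same $a$. For $0\le\lambda\le1$ we set

$$f_\lambda=(1-\lambda)f_0+\lambda f_1,\qquad v_\lambda=\frac{(1-\lambda)v_0f_0+\lambda v_1f_1}{f_\lambda}.\tag{7}$$

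The potential $v_\lambda$ lies pointwise between $v_0$ and $v_1$. Its zero-energy solution is $f_\lambda$, so its scattering length is $a$.

We drop the index $\lambda$ and denote $\partial_\lambda$ by a dot. The function $\dot f$ vanishes outside the unit disc, and

$$\dot vf=-h\dot f,\qquad\int\dot vf^2=0,\qquad\dot{\mathcal A}=-2\int f\dot f.\tag{8}$$

## III. Universal thermodynamics

**Theorem.** *Let $v_0,v_1$ be admissible potentials with the same scattering length. As $E\to0$, uniformly in $\mu/T$,*

$$P_1-P_0=-\frac{\mathcal A_1-\mathcal A_0}{32\pi^2}\,\mu_+^3+o(E^3).\tag{9}$$

*If $T\to0$ at fixed $\mu/T\neq0$, then*

$$P_1-P_0=-\Big(\frac{\tilde g(T)}{4\pi}\Big)^2[\mathcal A_1-\mathcal A_0+o(1)]\,D_0P_0.\tag{10}$$

To deduce Eq. (2), fix one admissible potential $v_*$ with $a=1$. Since $\tilde g$ is a one-to-one function of $a^2T$, we can define $\mathcal F$ by

$$\frac{T^2}{4\pi}\mathcal F\Big(\frac\mu T,\tilde g(T)\Big)=P_*(\mu,T)+\frac{\mathcal A_*}{32\pi^2}\mu_+^3 .\tag{11}$$

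By dimensional analysis the same identity holds, with the same $\mathcal F$, for every dilated potential $a^{-2}v_*(r/a)$. Comparing an arbitrary $v$ with this potential by means of Eq. (9) gives Eq. (2).

Because Eq. (9) is uniform, it also holds at $T=0$. A Legendre transformation, with $\mu\sim8\pi D/|\ln Da^2|$ [4], gives the first nonuniversal term of the ground-state energy density:

$$e_1(D)-e_0(D)=16\pi\,[\mathcal A_1-\mathcal A_0+o(1)]\,\frac{D^3}{|\ln Da^2|^3}.\tag{12}$$

The next two sections prove the theorem.

## IV. Correlations near the quantum critical point

We use the notation

$$\ell=\ln E^{-1/2},\qquad g=\frac{4\pi}{\ell}\sim\tilde g(E),\qquad\ell_t=2+\tfrac12\ln(1+t),\qquad t_0=\frac1{100E}\le\frac\beta{100},$$

where $\beta=1/T$. The kernel of $e^{t\Delta}$ is $p_t$, and $\psi_t=p_t*\psi$.

The limit $L\to\infty$ is always taken first. The symbol $o(\cdot)$ refers to the subsequent limit along an arbitrary sequence $(\mu,T)\to0$, at fixed $\lambda$. Constants implied by $\lesssim$ and $O(\cdot)$ are independent of $\mu,T,L,\lambda$.

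Fields are regarded as periodic functions on the plane. The periodic images of $v$ change the few-body heat kernels by amounts that vanish in $L^1$ as $L\to\infty$. These kernels act only on quantities bounded uniformly in $L$, so we omit the images.

### A. Equations of motion and bounds

We regard $\Omega=Z^{-1/2}e^{-\beta H/2}$ as a unit vector in the space of Hilbert–Schmidt operators, on which the fields act from the left. Let $\mathcal L=[H,\cdot\,]$, and let $\Pi$ be the commutator with the total momentum. These are commuting self-adjoint operators.

For $x=(x_1,\dots,x_n)$ we set $\Psi_n(x)=\psi(x_1)\cdots\psi(x_n)\Omega$, so that $\|\Psi_n(x)\|^2$ is the $n$-body density. The commutation relations give

$$(\mathcal L+h_n+V-n\mu)\Psi_n=0,\qquad V(x)=\sum_i\int dy\,v(x_i-y)\psi^\dagger(y)\psi(y),\tag{13}$$

where $h_n$ is the $n$-body Hamiltonian acting on $x$. In integrated form,

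$$\Psi_n=e^{-t(\mathcal L+h_n-n\mu)}\Psi_n-\int_0^tds\,e^{-s(\mathcal L+h_n-n\mu)}V\Psi_n.\tag{14}$$

Since $v\geq0$, the Feynman–Kac formula gives

$$0\le\psi(x_1)\cdots\psi(x_n)e^{-tH}\le e^{n\mu t}e^{-tH}\int dx'\,e^{-th_n}(x,x')\,\psi(x'_1)\cdots\psi(x_n').\tag{15}$$

Inequalities of this kind refer to kernels in the position representation, and they imply the same inequalities for Hilbert–Schmidt norms. One may always replace $e^{-th_n}$ by the larger free kernel.

We need two further inputs. The first concerns the local particle number $\mathcal N=1+\int\theta\psi^\dagger\psi$, with $\theta(x)=e^{-\sqrt E|x|}$. Appendix A shows that

$$\langle\mathcal N^k\rangle\le C_k(\bar D/E)^k\tag{16}$$

with $\bar D=\ell E$. In this subsection and in Secs. V A and V B, $\bar D$ may be any number in $[E,\ell E]$ for which Eq. (16) holds.

The second input concerns the few-body problem and is proved in Appendix B. Let $u_n(x,t)=(e^{-th_n}1)(x)$. We call $x$ *close* if two of its points are within distance 1. We set $\sigma_t(x)=1/\ell_t$ in that case and $\sigma_t(x)=1$ otherwise. Then

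$$u_n(x,t)\lesssim\sigma_t(x),\tag{17}$$

$$u_3(x,t)\lesssim\ell_t^{-3}\big[\ln^2(2+\operatorname{diam}x)+\ell_t\ln\ell_t\big]\qquad(x\text{ close}).\tag{18}$$

For $n\le3$, $t\to\infty$ and $|x|^2=o(t)$,

$$\Big\|e^{-th_n}(x,\cdot)-p_t^{\otimes n}\prod_{i<j}\frac{f(x_i-x_j)}{\ell_t}\Big\|_1=o(\sigma_t(x)).\tag{19}$$

If $\phi$ is a signed measure on the unit disc with total variation $O(1)$, we put $q_t=e^{-th}\phi$ and $\kappa=\int f\,d\phi$. For $k=0,1$,

$$\|h^kq_t\|_1\lesssim\frac1{t^k\ell_t},\qquad\Big\|h^kq_t-\frac\kappa{\ell_t}(-2\Delta)^kp_{2t}\Big\|_1=o\Big(\frac1{t^k\ell_t}\Big)\quad(t\to\infty).\tag{20}$$

If moreover $\phi$ is even and $\kappa=0$, then

$$|q_t|\lesssim\frac{\ell_t}{t}\,p_{Ct}\qquad(t\geq1).\tag{21}$$

*Bound on $\Psi_n$.* Writing $u_n(x)=u_n(x,t_0)$, we have

$$\|e^{-s\mathcal L}\Psi_n(x)\|\lesssim\bar D^{n/2}u_n(x)\qquad(0\le s\le40t_0).\tag{22}$$

To see this, use Eq. (15) with $t=2t_0$ and $e^{-2t_0h_n}\le e^{-t_0h_n}e^{t_0\Delta}$. It remains to bound $e^{-s'\mathcal L}X\Omega$ for $X=\prod_i\psi_{t_0}(x_i')$ and $s'=s+2t_0\le\beta/2$. Since $e^{-\beta\mathcal L/2}X\Omega=\Omega X$, the spectral theorem gives

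$$\|e^{-s'\mathcal L}X\Omega\|^2\le\langle X^\dagger X\rangle+\langle XX^\dagger\rangle .$$

Both terms are $O(\bar D^n)$, by normal ordering, the Cauchy–Schwarz inequality with $\int p_{t_0}^2/\theta\lesssim E$, translation invariance and Eq. (16).

*Contraction formula.* For $0\le s\le10t_0$,

$$\begin{aligned}\langle\psi^\dagger(y)\Psi_n(x),e^{-s\mathcal L}\psi^\dagger(y')\Psi_n(x')\rangle={}&e^{\mu s}p_s(y-y')\langle\Psi_n(x),e^{-s\mathcal L}\Psi_n(x')\rangle\\&+O\big(\bar D^{n+1}u_n(x)u_n(x')\big).\end{aligned}\tag{23}$$

The left-hand side is a trace of nonnegative kernels containing $G=\psi(y)e^{-sH}\psi^\dagger(y')$. Equation (15) and its adjoint give

$$G\le e^{\mu s}p_s(y-y')e^{-sH}+e^{2\mu s}\psi_s^\dagger(y')e^{-sH}\psi_s(y).$$

For a lower bound we keep only the paths on which the particle created at $y'$ is the one annihilated at $y$. Applying $e^{-z}\geq1-z$ to its interaction with the other particles gives

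$$e^{-\mu s}G\geq p_s(y-y')e^{-sH}-\int_0^sds'\!\int dz\,p_{s-s'}(y-z)p_{s'}(z-y')\,e^{-(s-s')H}V(z)e^{-s'H}.$$

We move the fields in $V(z)$ outward with Eq. (15). In both bounds the last term is then controlled by an integral of scalar products of two vectors $\Psi_{n+1}$. Its total weight is $O(1)$, because $sp_s\lesssim1$. Equation (23) follows from Eq. (22) and $u_{n+1}(x,y)\le u_n(x)$.

Now $V\Psi_n(x)=\sum_i\int dy\,v(x_i-y)\psi^\dagger(y)\Psi_{n+1}(x,y)$, and $v*p_s\lesssim(1+s)^{-1}$. Hence, for $s\le5t_0$,

$$\|e^{-s\mathcal L}V\Psi_n(x)\|\lesssim\big[(1+s)^{-1/2}+\bar D^{1/2}\big]\bar D^{(n+1)/2}u_n^+(x).\tag{24}$$

Here $u_n^+(x)\lesssim1/\ell$ is the supremum of $u_{n+1}(x,y)$ over all $y$ within distance 1 of some $x_i$.

### B. Short-distance factorization

Let $\bar D=\ell E$, $t_*=1/(E\sqrt\ell)$ and $\varphi=\psi_{t_*}(0)$. This field is almost classical, since $[\varphi,\varphi^\dagger]=1/(8\pi t_*)=o(\bar D)$. For $n\le3$ and $E(s+|x|^2)\to0$, we claim that

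$$e^{-s\mathcal L}\Psi_n(x)=\prod_{i<j}\frac{f(x_i-x_j)}\ell\;\varphi^n\Omega+o\big(\bar D^{n/2}\sigma_{t_0}(x)\big).\tag{25}$$

Choose $t$ such that $s+|x|^2+t_*\ll t\ll1/E$. Then $\ell_t\sim\ell$. Apply $e^{-s\mathcal L}$ to Eq. (14) at time $t-s$. By Eqs. (17) and (24), the norm of the integral is at most

$$C\frac{\bar D^{(n+1)/2}}{\ell}\int_0^tds'\,\big(s'^{-1/2}+\bar D^{1/2}\big)\sigma_{s'}(x)\lesssim\bar D^{n/2}\sigma_t(x)\,\frac{\sqrt{\bar Dt}+\bar Dt}{\ell},$$

and the last fraction tends to zero.

By Eqs. (19) and (22), the other term has the form (25) with $\varphi^n\Omega$ replaced by $S=e^{-t\mathcal L}\psi_t(0)^n\Omega$, which depends on neither $x$ nor $s$. Taking $s=0$ and averaging over $x$ with the weight $p_{t_*}^{\otimes n}$ gives $\varphi^n\Omega=S+o(\bar D^{n/2})$. This proves Eq. (25).

Averaging over all points but one gives

$$\psi(y)\varphi^{n-1}\Omega=\varphi^n\Omega+o(\bar D^{n/2})\qquad(E|y|^2\to0).\tag{26}$$

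### C. Local condensation

Lieb and Yngvason [4] proved that $e(D)=4\pi D^2|\ln Da^2|^{-1}[1+o(1)]$ as $D\to0$. For any $\eta\in(0,1)$, the free energy density lies between $(1-\eta)e(D)-\pi T^2/(24\eta)$ and $e(D)$. The lower bound follows by treating a fraction $\eta$ of the kinetic energy as an ideal gas.

The free energy density is therefore $gD^2/2+o(E\bar D)$ for $D\lesssim\bar D$. By convexity,

$$D=\frac{\mu_+}{g}+o(\bar D),\qquad P=\frac{\mu_+^2}{2g}+o(E\bar D).\tag{27}$$

Equation (25) gives $\|\varphi\Omega\|^2=D+o(\bar D)$. We now smear Eq. (13) for $n=1$ with $p_{t_*}$ and use Eqs. (5), (25) and (26):

$$\begin{aligned}\langle\varphi\Omega,(\mathcal L+\Pi^2-\mu)\varphi\Omega\rangle&=-\iint p_{t_*}(x)v(x-y)\langle\psi(y)\varphi\Omega,\Psi_2(x,y)\rangle\\&=-g\langle(\varphi^\dagger\varphi)^2\rangle+o(E\bar D).\end{aligned}$$

The inequality $\omega\geq T(1-e^{-\beta\omega})$ implies $\langle\varphi\Omega,\mathcal L\varphi\Omega\rangle\geq-T[\varphi,\varphi^\dagger]=-o(E\bar D)$. Consequently

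$$\|\Pi\varphi\Omega\|^2+g\operatorname{Var}(\varphi^\dagger\varphi)\le\mu D-gD^2+o(E\bar D)=o(E\bar D).\tag{28}$$

Both terms on the left are nonnegative, so both are small. The bound on the variance, together with $\langle(\varphi^\dagger\varphi)^4\rangle\lesssim\bar D^4$, gives

$$\|\varphi^3\Omega\|^2=D^3+o(\bar D^3).\tag{29}$$

The bound on the first term shows that the field is constant on the scale $E^{-1/2}$. More precisely, for fixed $k_0\in L^1(\mathbb R^4)$ and $k(x)=E^2k_0(\sqrt Ex)$,

$$\int k\,\Psi_2=\Big(\int k_0\Big)\varphi^2\Omega+o(\bar D).\tag{30}$$

Indeed, smoothing $k$ with $p_{t_*}^{\otimes2}$ changes it by $o(1)$ in $L^1$. We may therefore replace $\Psi_2(x)$ by $\varphi_1\varphi_2\Omega$, with $\varphi_i=\psi_{t_*}(x_i)$. For $|x_i|\lesssim E^{-1/2}$, the differences $d_i=\varphi_i-\varphi$ satisfy

$$\|d_i\Omega\|\le|x_i|\,\|\Pi\varphi\Omega\|=o(\bar D^{1/2}).$$

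Finally $\varphi_1\varphi_2-\varphi^2=\varphi_1d_2+\varphi d_1$, and $\|\varphi_1d_2\Omega\|^2\le\|d_2\Omega\|\,\|\varphi_1^\dagger\varphi_1d_2\Omega\|=o(\bar D^2)$. The term $\varphi d_1\Omega$ is bounded in the same way.

## V. Correction to scaling

We write $\Psi_2(r)=\Psi_2(r/2,-r/2)$ and $\epsilon=\bar D/\ell$. Equation (13) and the derivative of the finite-volume pressure along the path (7) become

$$(\mathcal K+h+V)\Psi_2(r)=0,\qquad\mathcal K=\mathcal L+\tfrac12\Pi^2-2\mu,\qquad\dot P=-\frac12\int\dot v(r)\|\Psi_2(r)\|^2 .$$

For a measure $\phi$ as in Sec. IV A, we define the pair amplitude $A[\phi]=\int\Psi_2\,d\phi$. Let $1/(100\bar D)\le\tau\le t_0$. Equation (14) gives $A[\phi]=A_\tau-R$, where

$$A_\tau=e^{-\tau\mathcal K}\!\int q_\tau\Psi_2,\qquad R=\int_0^\tau dt\,e^{-t\mathcal K}W_t,\qquad W_t=\int q_t\,V\Psi_2.\tag{31}$$

By Eq. (24),

$$\|e^{-s\mathcal K}W_t\|\lesssim\big[(1+s)^{-1/2}+\bar D^{1/2}\big]\bar D^{3/2}w(t),\qquad w(t)=\int|q_t|\,u_2^+.\tag{32}$$

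### A. Reduction to the energy of a close pair

For $|r|\le1$, write $\Psi_2(r)=f(r)A+B(r)$ with $A=\Psi_2(0)/f(0)$. Then $B(r)=A[\phi]$ for

$$\phi=\tfrac12(\delta_r+\delta_{-r})-\frac{f(r)}{f(0)}\delta_0 .$$

This measure is even and has $\kappa=0$. Equations (18) and (21) give $w(t)\lesssim\ell_t^3(1+t)^{-1}\ell^{-2}\ln\ell$. Using Eqs. (31) and (32) with $\tau=t_0$, we obtain

$$\|B(r)\|\lesssim\bar D^{3/2}\ell^{-2}\ln\ell+E^2\ell^5=o(\epsilon^{3/2}).$$

Since $\int\dot vf^2=0$, it follows that $\dot P=-\langle A,\int\dot vf\Psi_2\rangle+o(\epsilon^3)$. By Eq. (8),

$$\int\dot vf\,\Psi_2=-\int\dot f\,h\Psi_2=\int\dot f\,(\mathcal K+V)\Psi_2 .$$

The term containing $V$ produces scalar products of two vectors $\Psi_3$ whose arguments all lie in a fixed disc. By Eqs. (18) and (22) it is $O(\bar D^3\ell^{-4}\ln^2\ell)$. Thus, uniformly in $\lambda$,

$$\dot P=-\langle A,\mathcal KA'\rangle+o(\epsilon^3),\qquad A'=A[\dot f].\tag{33}$$

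The amplitudes $A$ and $A'$ have $\kappa=1$ and $\kappa'=-\dot{\mathcal A}/2$. Primed amplitudes and kernels will refer to $A'$. Equation (33) is a finite-range counterpart of the effective-range relation derived by Werner and Castin [9] near the zero-range limit.

### B. Order of magnitude

For both amplitudes, Eqs. (18) and (20) and the Gaussian tail of $q_t$ allow us to take

$$w(t)=C\ell^{-3}\Big(\ell_t+\frac{\ell\ln\ell}{\ell_t}\Big)\tag{34}$$

in Eq. (32). The equation of motion gives

$$\mathcal KA_\tau=-J_\tau-e^{-\tau\mathcal K}W_\tau,\qquad J_\tau=e^{-\tau\mathcal K}\int(hq_\tau)\Psi_2 .$$

From Eqs. (20), (22) and (32),

$$\|A_\tau\|\lesssim\epsilon,\qquad\|J_\tau\|\lesssim\frac\epsilon\tau,\qquad\|R\|\lesssim\epsilon^2\tau,\qquad\|e^{-\tau\mathcal K}W_\tau\|+\|W_\tau\|\lesssim\epsilon^2.\tag{35}$$

For the last norm we used Eq. (23) at $s=0$. It gives $\|W_\tau\|^2\lesssim\bar D^3\ell^{-2}\|q_\tau\|_2^2+\bar D^4w(\tau)^2$, where $\|q_\tau\|_2^2\lesssim\|q_{\tau/2}\|_1^2/\tau$.

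We now expand

$$\langle A,\mathcal KA'\rangle=\langle A_\tau,\mathcal KA'_\tau\rangle-\langle R,\mathcal KA'_\tau\rangle-\langle\mathcal KA_\tau,R'\rangle+I,\tag{36}$$

where

$$I=-\int_0^\tau\!dt\int_0^\tau\!dt'\;\partial_s\Gamma(t,t',s)\big|_{s=t+t'},\qquad\Gamma(t,t',s)=\langle W_t,e^{-s\mathcal K}W'_{t'}\rangle .$$

The function $\Gamma$ is analytic in $s$ for $0<\operatorname{Re}s<10t_0$. Equation (32) and Cauchy's estimate give

$$|\partial_s\Gamma|\lesssim\frac{\bar D^3}{s}\Big(\frac1{1+s}+\bar D\Big)w(t)w(t').\tag{37}$$

We use $2w(t)w(t')\le w(t)^2+w(t')^2$ in the first term and $t+t'\geq\sqrt{tt'}$ in the second. This yields

$$|I|\lesssim\bar D^3\int_0^\tau dt\,w(t)^2\ln\Big(1+\frac1t\Big)+\epsilon^4\tau\lesssim\epsilon^3.\tag{38}$$

Altogether,

$$\dot P=\langle A_\tau,J'_\tau\rangle+O(\epsilon^3).\tag{39}$$

With $\bar D=\ell E$ and $\tau=t_0$, this gives $|\dot P|\lesssim E^3$ uniformly in $\lambda$. Universality up to order $E^3$ is thus established. By dominated convergence, it remains only to find the asymptotics of $\dot P$ at fixed $\lambda$.

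### C. Low-energy contribution

Let $\bar D=\ell E$, so that $\epsilon=E$. First keep $E\tau$ fixed. The operator $e^{-\tau\Pi^2/2}$ averages the center of mass with the weight $p_{\tau/2}$. By Eq. (20), therefore,

$$J_\tau=\frac{\kappa}{\ell\tau}\,e^{-\tau(\mathcal L-2\mu)}X+o(E^2),\qquad X=-2\tau\int dx\,(\Delta p_{2\tau})(x_1-x_2)\,p_{\tau/2}\Big(\frac{x_1+x_2}2\Big)\Psi_2(x).$$

The kernel has zero integral, so $X=o(\bar D)$ by Eq. (30). Since $\|e^{-\tau\mathcal L}X\|^2\le\|X\|\,\|e^{-2\tau\mathcal L}X\|$, we obtain $J_\tau=o(E^2)$, and likewise $J'_\tau=o(E^2)$.

By a diagonal argument this remains true if $E\tau\to0$ slowly enough. We choose such a $\tau\geq t_*$ for this subsection and the next. By Eq. (35), the two cross terms in Eq. (36) are then $o(E^3)$, and

$$\langle A_\tau,\mathcal KA'_\tau\rangle=-\langle e^{-\tau\mathcal K}A_\tau,W'_\tau\rangle+o(E^3).$$

Equations (20) and (25) give $e^{-\tau\mathcal K}A_\tau=\varphi^2\Omega/\ell+o(E)$. Using also Eqs. (26) and (29), we find

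$$\begin{aligned}\langle\varphi^2\Omega,W'_\tau\rangle&=\sum_\pm\iint q'_\tau(r)\,v(y\pm r/2)\,\langle\psi(y)\varphi^2\Omega,\Psi_3(r/2,-r/2,y)\rangle\\&=2\,\frac{\kappa'}\ell\,\frac{4\pi}\ell\,D^3+o(\bar D^3/\ell^2).\end{aligned}$$

Since $\|W'_\tau\|\lesssim E^2$, we conclude that

$$\langle A_\tau,\mathcal KA'_\tau\rangle=-8\pi\kappa'(D/\ell)^3+o(E^3).\tag{40}$$

### D. Three-body contribution

The integral $I$ is spread over all logarithmic time scales. Fix a small $\eta>0$ and consider the region

$$\eta\le t'/t\le1/\eta,\qquad\eta\le\ell_t/\ell\le1-\eta .$$

Its complement contributes at most $[C\eta+o(1)]E^3$. Indeed, for $t'/t\notin[\eta,1/\eta]$ the factor $\ln(1+1/t)$ in Eq. (38) is replaced by $\ln(1+\eta/t)+\eta/(1+t)$. By Eq. (34), each of the two excluded intervals of $\ell_t$ contributes $[C\eta+o(1)]\ell^{-3}$ to the integral in Eq. (38). The remaining term is $E^4\tau=o(E^3)$.

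Inside the region, $t\to\infty$ and $\bar Dt\to0$. We evaluate $\Gamma$ for real $s$ of order $t$ with Eq. (23). Its error term is $O(\bar D^4\ell^{-4})=o(\bar D^3\ell^{-4}/t)$. In its main term, Eqs. (20) and (25) allow the replacements

$$q_t\to\frac{\kappa}{\ell_t}\,p_{2t},\qquad\Psi_3(r/2,-r/2,y)\to f(y\pm r/2)\,\frac{\ell_t^2}{\ell^3}\,\varphi^3\Omega\qquad(|y\pm r/2|\le1),$$

and similarly for the translated and evolved vector $\Psi_3$ in the second factor. Because $p_s\lesssim1/t$, the errors are again $o(\bar D^3\ell^{-4}/t)$.

Each of $W_t$ and $W'_{t'}$ supplies a factor $2\int vf=8\pi$. The points $r/2$ and $r'/2$ have the distributions $p_{t/2}$ and $p_{t'/2}$. The center of mass is averaged with $p_{s/2}$, and the third particle propagates with $p_s$. The convolution of these four Gaussians at the origin is $1/[2\pi(t+t'+3s)]$. With Eq. (29),

$$\Gamma(t,t',s)=\frac{32\pi\kappa'D^3\ell_t^2}{\ell^6\,(t+t'+3s)}+o\Big(\frac{\bar D^3}{\ell^4t}\Big).\tag{41}$$

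By Eq. (32), the analytic functions $z\mapsto t\ell^4\bar D^{-3}\Gamma(t,t',tz)$ are uniformly bounded on compact subsets of $\operatorname{Re}z>0$. Vitali's theorem therefore permits us to differentiate Eq. (41):

$$-\partial_s\Gamma\big|_{s=t+t'}=\frac{6\pi\kappa'D^3\ell_t^2}{\ell^6\,(t+t')^2}+o\Big(\frac{\bar D^3}{\ell^4t^2}\Big).$$

We integrate over $t'$, use $dt/t\sim2\,d\ell_t$, and finally let $\eta\to0$. The result is

$$I=\frac{12\pi\kappa'D^3}{\ell^6}\int_0^\ell\ell_t^2\,d\ell_t+o(E^3)=4\pi\kappa'(D/\ell)^3+o(E^3).\tag{42}$$

Three-body correlations thus cancel half of the low-energy contribution (40). By Eq. (27), $D/\ell=\mu_+/4\pi+o(E)$. Equations (33), (36), (40) and (42) give

$$\dot P=4\pi\kappa'\Big(\frac{\mu_+}{4\pi}\Big)^3+o(E^3)=-\frac{\dot{\mathcal A}}{32\pi^2}\,\mu_+^3+o(E^3).$$

Integration over $\lambda$ proves Eq. (9). For fixed $\mu/T>0$, Eq. (10) follows because $DP\sim\mu^3/2g^2$.

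### E. Normal phase

Now fix $\mu/T<0$, on which the constants may depend. We use Ginibre's loop representation [14]. It expresses $\langle\Psi_n(x),e^{-s\mathcal L}\Psi_n(x')\rangle$ as a sum over $n$ open Brownian paths that join $x$ to a permutation of $x'$ and have durations $j_i\beta-s$, with $j_i\geq1$.

The weight of the paths is the ideal-gas weight times a factor $\Xi\in[0,1]$. This factor is the average, over the interacting gas of closed loops, of the Boltzmann factor for all interactions involving the open paths. The correlation functions are therefore bounded by those of the ideal gas, and Eq. (16) holds with $\bar D=E$.

The same argument bounds the mean density of loops by its ideal value. Hence $1-\Xi$ is bounded by the sum of two terms:

- the indicator that two strands of the open paths come within distance 1 at equal times;
- the ideal-gas mean number of loops that come that close to the open paths.

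In units of $\sqrt\beta$ this distance tends to zero. Planar Brownian strands almost surely do not meet at equal times. By dominated convergence, $\Xi\to1$ for almost all paths. The rescaled correlation functions and $D/T$ thus tend to their ideal values, and so does $P/T^2$, by integration over $\mu$.

In the ideal gas $(\mathcal K-2\Delta)\Psi_2=0$. Equation (20) with $\tau=t_0$ and Wick's theorem then give

$$\langle A_\tau,J'_\tau\rangle=\frac{\kappa'}{\ell^2}\int\frac{d^2q\,d^2q'}{(2\pi)^4}\,n_qn_{q'}(q-q')^2+o\Big(\frac{T^3}{\ell^2}\Big)=\frac{2\kappa'}{\ell^2}DP+o\Big(\frac{T^3}{\ell^2}\Big),$$

where $n_q$ is the Bose distribution. The remainder in Eq. (39) is now $O(T^3/\ell^3)$, and Eq. (35) gives $|\dot P|\lesssim T^3/\ell^2$ uniformly in $\lambda$. Integration over $\lambda$ proves Eq. (10) and completes the proof of the theorem.

## VI. Comparison with perturbation theory

The theorem shows that two natural approximations fail as $\mu\to0$ at fixed potential. Inserting the two-body $T$ matrix at energy $-2\mu$ in the mean-field pressure gives a correction $+\mathcal A\mu^3/16\pi^2$, which has the wrong sign. The one-loop result of Ref. [10] contains a logarithm that is absent from Eq. (9).

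The second discrepancy provides a check of our coefficient. The following argument is heuristic and is not part of the proof.

Consider a weak potential with Fourier transform $g_0(1-\alpha q^2+\cdots)$. Then $\mathcal A\simeq-16\pi^2\alpha/g_0$ and $\tilde g\simeq g_0/(1+g_0\ell/4\pi)$. The terms dropped in Eq. (33) should be proportional to the three-body density at contact, and hence to $\tilde g^3\mu^3$. Mean-field theory has no term of order $\mu^3/g_0$, which fixes their size:

$$\delta P\simeq-\frac{\mathcal A\mu^3}{32\pi^2}\Big[1-\Big(\frac{\tilde g}{g_0}\Big)^3\Big].\tag{43}$$

For $g_0\ell\ll1$ this reduces to $3\alpha\mu^3\ell/8\pi$. That is exactly the logarithm found by expanding Eq. (29) of Ref. [10] to first order in the range parameter. The one-loop logarithm can thus be read as the beginning of a crossover toward Eq. (9), which is reached when $\tilde g\ll g_0$.

## VII. Conclusion

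We have proved the universal scaling form of the pressure of a two-dimensional Bose gas in a full neighborhood of the quantum critical point, with the optimal error $O(E^3)$. The leading correction depends on a single additional parameter, the effective area. No independent three-body parameter enters at this order, although three-body correlations are essential in fixing the coefficient. At fixed $\mu/T\neq0$ the correction has the same excluded-area form (3) on both sides of the transition.

The method does not compute $\mathcal F$ itself. When $\mu/T\to0$, which includes the BKT line, it shows that nonuniversal terms are $o(T^3)$, but we have not proved Eq. (3) there. Hard cores and the Bose–Hubbard model are not covered. In the latter, the lattice dispersion should give an additional term of order $T^3$.

## Appendix A: Moments of the local particle number

We prove Eq. (16) with $\bar D=\ell E$. Fix an integer $k\geq0$ and set $Y(x)=\chi\Psi_1(x)$, with $\chi=\theta(x)^{1/2}\mathcal N^{k/2}$. Then $\int\|Y\|^2\le\langle\mathcal N^{k+1}\rangle$. The gradient of $\chi$ with respect to $x$ and all the other particle positions obeys $|\nabla\chi|^2\lesssim E\chi^2$.

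An eigenfunction $\Phi$ of $H$ with eigenvalue $\mathcal E$ satisfies Agmon's identity, $\langle\chi\Phi,(H-\mathcal E)\chi\Phi\rangle=\int|\nabla\chi|^2|\Phi|^2$. Summing with the Boltzmann weights gives

$$\int dx\,\langle Y,(\mathcal L-\Delta+V-\mu)Y\rangle\lesssim E\langle\mathcal N^{k+1}\rangle.\tag{A1}$$

We control $\mathcal L$ by an argument of energy–entropy type [15]. The Fourier components of $Y$ are $X_q\Omega$, with

$$X_q=\mathcal N^{k/2}L^{-1}\int dx\,e^{-iqx}\theta(x)^{1/2}\psi(x).$$

The inequality $\omega\geq-Te^{-\beta\omega}$ gives

$$\sum_q\langle X_q\Omega,(\mathcal L+q^2/2)X_q\Omega\rangle\geq-T\sum_qe^{-\beta q^2/2}\langle X_qX_q^\dagger\rangle\geq-CT\langle\mathcal N^{k+1}\rangle .$$

In the last step we normal ordered the two fields and used $T\int\theta\lesssim1$. Therefore

$$\int dx\,\big(\|\nabla Y\|^2+\langle Y,VY\rangle\big)\lesssim E\langle\mathcal N^{k+1}\rangle.\tag{A2}$$

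Next let $Q$ be a square of side $b\geq2$, and let $y\in Q$. Then

$$\int_Qdx\,\big(|\nabla u|^2+v(x-y)|u|^2\big)\geq\frac{c}{b^2\ln b}\int_Q|u|^2.\tag{A3}$$

This is a crude form of Dyson's lemma [4]. If $v\geq c$ for $|r|\le r_0$, the Cauchy–Schwarz inequality along a ray from $y$ gives

$$|u(r)|^2\lesssim\ln b\int_0^r\big(|u'|^2+v|u|^2\big)r'dr'\qquad(r_0\le r\le2b).$$

Integration over $Q$ yields Eq. (A3).

We tile the torus with squares of area $b^2\simeq1/(K\ell E)$, where $K$ is a large constant. We apply Eq. (A3) in the variable $x$ on each square that contains another particle. The particles that are alone in their square contribute at most $CK\ell$ to $\mathcal N$, and removing one particle reduces $\mathcal N$ by at most a factor 2. The left-hand side of Eq. (A2) is thus at least

$$c\,2^{-k}KE\,\langle\mathcal N^k(\mathcal N-CK\ell)\rangle .$$

For $K$ large enough we obtain $\langle\mathcal N^{k+1}\rangle\le C_k\ell\langle\mathcal N^k\rangle$. Equation (16) follows by induction.

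## Appendix B: Two- and three-body propagators

The estimates (17)–(19) are analogous to the logarithmic noncollision probabilities of planar random walks [16]. We derive them directly.

*Survival probabilities.* For $n=2,3$ let $F(x)=\prod_{i<j}f(x_{ij})$, with $x_{ij}=x_i-x_j$, and let $\nu=n(n-1)/2$. Take $t$ large, $|x|^2\le t$ and $t\ell_t^{-4}\le t'\le t$.

For free particles at time $t'$, all mutual distances lie in $[\sqrt t\,\ell_t^{-5},\sqrt t\,\ell_t]$ outside an event of probability $O(\ell_t^{-6})$. This event contributes $O(\ell_t^{-3})$ to the mean of $F+\ell_t^3$. Since the interacting kernel is smaller than the free one,

$$e^{-t'h_n}F(x)=[1+o(1)]\,\ell_t^\nu\,u_n(x,t')+O(\ell_t^{-3}).\tag{B1}$$

For $n=2$ the left-hand side equals $F(x)$. This proves Eq. (17), because $u_n$ is bounded by the value of $u_2$ for any pair.

For $n=3$, Eq. (5) gives

$$|h_3F|\lesssim\sum_{(ijk)}\frac{f(x_{jk})}{(1+|x_{ij}|)(1+|x_{ik}|)} .$$

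The numerator is $O(\ell_t)$ if $|x_{jk}|\le t$, and otherwise the whole term is $O(\ell_t/t)$. Integrating independently over particles $j$ and $k$, we find $e^{s\Delta/2}|h_3F|\lesssim\ell_t/(1+s)$ for $s\le t$. With $e^{-sh_3}\le e^{-sh_3/2}e^{s\Delta/2}$ and Eq. (17),

$$|e^{-t'h_3}F(x)-F(x)|\lesssim\ell_t\int_0^t\frac{\sigma_s(x)\,ds}{1+s}.\tag{B2}$$

This is $O(\ell_t\ln\ell_t)$ if $x$ is close and $O(\ell_t^2)$ otherwise. Equations (B1) and (B2) prove Eq. (18) for $\operatorname{diam}x\le\sqrt t/2$. For larger diameters Eq. (18) follows from Eq. (17). They also give

$$u_n(x,t')=F(x)/\ell_t^\nu+o(\sigma_t(x)).\tag{B3}$$

*Shape of the kernel.* Take $t'=t\ell_t^{-4}$. We have $e^{-th_n}(x,\cdot)\le e^{-t'h_n}e^{(t-t')\Delta}(x,\cdot)$, and by Eq. (B3) the two sides have the same integral up to $o(\sigma_t)$. They therefore differ by $o(\sigma_t)$ in $L^1$.

During the time $t'$ the particles move less than $\sqrt t/\ell_t$, except with probability $O(e^{-c\ell_t^2})$. For $|x|^2=o(t)$ the right-hand side is thus $u_n(x,t')p_t^{\otimes n}+o(\sigma_t)$ in $L^1$. This proves Eq. (19), the case $n=1$ being trivial. Integration over the center of mass gives Eq. (20) for $k=0$.

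*Time derivatives.* For a nonnegative self-adjoint operator, a Gaussian upper bound on the heat kernel implies Gaussian bounds on its time derivatives [17]. In our case,

$$|h^ke^{-th}(r,r')|\le C_kt^{-k}p_{Ct}(r-r').\tag{B4}$$

Hence $\|h^kq_t\|_1\lesssim t^{-k}\|q_{t/2}\|_1\lesssim t^{-k}/\ell_t$. On the interval $[t,2t]$, the function $s\mapsto\ell_tq_s-\kappa p_{2s}$ is $o(1)$ in $L^1$ and has second derivative $O(t^{-2})$. By Taylor's formula its first derivative is $o(1/t)$. This is Eq. (20) for $k=1$.

*The case $\kappa=0$.* Stereographic projection turns $h$ into a strictly positive Schrödinger operator on the sphere. The equation $h\xi=\phi$ therefore has a unique solution that is bounded at infinity, and its local $L^1$ norms are $O(1)$.

Green's formula applied to $\xi$ and $f$ gives $4\pi\xi(\infty)=\kappa=0$. Outside the unit disc $\xi$ is harmonic and even, so it has no dipole term. Thus $|\xi|\lesssim|r|^{-2}$ and $|\nabla\xi|\lesssim|r|^{-3}$ for $|r|\geq2$.

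Let $\xi_t$ be $\xi$ smoothly cut off between $2\sqrt t$ and $3\sqrt t$. Then $\phi=h\xi_t+\zeta_t$, where $\|\xi_t\|_1\lesssim\ell_t$ and $\|\zeta_t\|_1\lesssim1/t$, and both functions vanish for $|r|>3\sqrt t$. Equation (B4) now gives Eq. (21).
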